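\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}
\usepackage[parfill]{parskip}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Fix}{Fix}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{cora}[thma]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{claim}[thm]{Claim}
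\numberwithin{equation}{section}
\newenvironment{proofclaim}
 {\begin{proof}\renewcommand{\qedsymbol}{$\lozenge$}}{\end{proof}}

\title[Orbit closures on hyperk\"ahler manifolds]{Orbit closures for automorphism groups of hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Zariski dense orbits of large automorphism groups of projective hyperk\"ahler manifolds have semi-algebraic closure, and that the corresponding ergodic invariant measures are analytic volumes. A group is large if it contains a translation of infinite order along a non-isotrivial Lagrangian fibration and does not preserve that fibration. Under two further assumptions, such an orbit is dense either in the manifold or in a union of components of real loci.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivations and results}
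A \emph{hyperk\"ahler manifold} is a simply connected compact K\"ahler manifold $X$ whose holomorphic $2$-forms are the multiples of a symplectic form $\sigma$. In this paper $X$ is always projective and has complex dimension $2n$. When $n=1$, it is a K3 surface. The discrete group $\Aut(X)$ preserves the volume form $(\sigma\wedge\overline\sigma)^n$, and a basic problem is to describe the orbit closures and the invariant measures of its subgroups. For surfaces, this problem was studied in depth by Cantat and Dujardin. In higher dimensions, an ergodicity theorem of Amerik--Verbitsky describes almost every orbit, but it gives no information on a given orbit or on singular measures. We solve the problem, in every dimension, for all the Zariski dense orbits and measures of the following class of groups.

A \emph{twist} is an automorphism of infinite order that preserves every fiber of a Lagrangian fibration $\pi\colon X\to B$ and acts by translation on the smooth fibers. Every parabolic automorphism that preserves a Lagrangian fibration has a power which is a twist~\cite{AV23,AC}. We denote by $e\in\NS(X)$ the pull-back of an ample class of $B$. A subgroup $\Gamma\subset\Aut(X)$ will be called \emph{large} if it contains a twist whose fibration $\pi$ is not isotrivial, and if it does not preserve the line $\R e$.

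The answer is phrased in terms of the real algebraic variety of dimension $4n$ that underlies~$X$. The word ``Zariski'' alone always refers to the complex Zariski topology.

\begin{thma}[Theorem~\ref{thm:orbits}]\label{A}
Let $\Gamma\subset\Aut(X)$ be large. The closure of a Zariski dense $\Gamma$-orbit is a semi-algebraic set of pure dimension $d$, where $d$ is even and $2n\leq d\leq 4n$. If $d=4n$, then the orbit is dense. In particular, an orbit is dense in $X$ if and only if no proper real algebraic subset contains it.
\end{thma}

\begin{thma}[Theorem~\ref{thm:measures}]\label{B}
Let $\Gamma\subset\Aut(X)$ be large and let $\mu$ be an ergodic $\Gamma$-invariant probability measure with Zariski dense support. The support of $\mu$ is one of the semi-algebraic sets of Theorem~\ref{A}, and it determines $\mu$. Away from a $\mu$-null semi-algebraic subset of smaller dimension, $\mu$ has a positive real analytic density on its support. If $d=4n$, then $\mu$ is the normalized volume of $X$.
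\end{thma}

Every even dimension between $2n$ and $4n$ occurs (Example~\ref{ex:hilbert}), and both theorems fail if isotrivial fibrations are allowed (Example~\ref{ex:kummer}). Two additional assumptions lead to a complete list. Recall that a \emph{real structure} on $X$ is an anti-holomorphic involution $s$. Its \emph{real locus} is the fixed point set $\Fix(s)$.

\begin{thma}[Theorem~\ref{thm:real}]\label{C}
Let $\Gamma\subset\Aut(X)$ be large. Assume that the very general fiber of $\pi$ is a simple abelian variety and that the span of the $\Gamma$-orbit of $e$ contains an ample class. There is a finite, possibly empty, set of real structures on $X$ with the following properties.
\begin{enumerate}
\item The closure of a Zariski dense orbit is either $X$ or a union of connected components of their real loci.
\item An ergodic invariant probability measure with Zariski dense support is either the normalized volume or the normalized restriction of $|\sigma^n|$ to such a union.
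\end{enumerate}
\end{thma}

These assumptions are met in every dimension, including by manifolds with no real structure (Example~\ref{ex:generic}). On such a manifold, Zariski dense orbits are dense. When $n\geq 2$, we do not study the orbits that lie in a proper complex subvariety. For surfaces, we can account for all the orbits.

\begin{cora}[Corollary~\ref{cor:K3}]\label{D}
Let $\Gamma$ be a large group of automorphisms of a projective K3 surface, and assume that no curve has a finite $\Gamma$-orbit. Then every orbit is finite, dense, or dense in a finite union of components of real loci.
\end{cora}

\subsection{Related results}
The closest earlier work concerns surfaces. Cantat studied groups generated by twists on K3 surfaces in~\cite{Can}. Cantat--Dujardin then classified the ergodic invariant measures of non-elementary groups containing a parabolic element, on any projective surface~\cite{CD-inv}. Those with Zariski dense support have an analytic density, either on the complex surface or on a totally real analytic surface. They also obtained results on orbit closures, most notably under a uniform expansion hypothesis~\cite{CD-hyp,CD-survey}. Their invariant surfaces are real analytic objects. To our knowledge, the facts that these surfaces are semi-algebraic, and that they come from real structures in the setting of Corollary~\ref{D}, are new even for K3 surfaces.

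In higher dimensions, Amerik--Verbitsky proved that a twist has dense orbits in almost every fiber, and that two twists with different fibrations act ergodically for the volume~\cite{AV23}. Amerik--Cantat showed that the translation vector of a twist has maximal variation~\cite{AC}, a result that we rely on. Finite orbits are a different, arithmetic, subject, for which we refer to~\cite{CD-fin,DTA}.

There is a parallel story for character varieties, where Dehn twists play the role of our twists. Bouilly--Faraco--Maret proved that infinite mapping class group orbits are dense in Deroin--Tholozan components~\cite{BFM}, building on an argument of Cantat--Loray for the 4-punctured sphere~\cite{CL}. Invariant measures on these components are the topic of~\cite{BM}. Algebraicity theorems for $\Aut(F_n)$ acting on representations into compact groups appear in~\cite{CDMB}.

\subsection{Some ideas about the proof}
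We take our strategy from~\cite{BFM}. The iterates of a twist at an \emph{irrational} point fill a torus. If the tori of several twists are \emph{transverse}, then one irrational point in an orbit closure forces that closure to contain an open set. In~\cite{BFM}, the irrational point is supplied by Selberg's Lemma. We run this argument inside a component $S$ of the real Zariski closure of the orbit.

Transversality comes from a dimension count: on $S$, the generic tori of two twists are the two rulings of a local product (Lemma~\ref{lem:count}).

Irrationality is the main difficulty. A Dehn twist in~\cite{BFM} rotates circles, so its angle is either rational or irrational. Here a twist translates tori of dimension $2n$. The points where the translation satisfies an extra rational relation form countably many transcendental hypersurfaces, which algebraic genericity does not allow us to avoid. We get around this by using many twists at once. The periods of different fibrations are independent, and an Ax--Schanuel argument shows that the points which are exceptional for $\dim S+1$ twists lie in countably many proper real \emph{algebraic} subsets (Proposition~\ref{prop:irrational}).

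This is enough for measures, but not for orbits, which are countable. We still need an analytic germ in the orbit closure that lies in no proper real algebraic subset of $S$. To find it, we combine a $p$-adic substitute for Selberg's Lemma (Lemma~\ref{lem:selberg}) with a degree bound coming from the Beauville--Bogomolov form (Claim~\ref{claim:degree}).

\subsection{Organization of the paper}
Section~\ref{sec:background} collects the results that we quote. Section~\ref{sec:transversality} is about transversality and Section~\ref{sec:preliminaries} about irrationality. Theorems~\ref{A} and~\ref{B} are proved in Sections~\ref{sec:proof} and~\ref{sec:measures}. Section~\ref{sec:real} contains the proof of Theorem~\ref{C} and the examples.

\textit{Notation:} Inside a longer proof, the proof of a claim ends with~$\lozenge$.

\section{Background on twists}\label{sec:background}

\subsection{Overview}
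We describe how a twist acts on cohomology (Section~\ref{sec:cohomology}) and on the fibers of its fibration (Sections~\ref{sec:betti} and~\ref{sec:periods}). We then fix our conventions about real algebraic sets (Section~\ref{sec:real-sets}). Unless stated otherwise, $\Gamma$ is a large subgroup of $\Aut(X)$.

\subsection{Action on cohomology}\label{sec:cohomology}
The Beauville--Bogomolov form $q$ on $H^2(X,\Z)$ satisfies the Fujiki relation $\int_X v^{2n}=c\,q(v)^n$ with $c>0$. Its restriction to $\NS(X)_\R$ is non-degenerate with exactly one positive direction, and $q(a,D)>0$ if $a$ is ample and $D$ is a non-zero effective divisor. The automorphisms that fix a given ample class form a finite group. See~\cite{Huy} for these facts. We also need that $\Aut(X)$ is finitely generated~\cite{CF}.

The class $e$ of a Lagrangian fibration is nef and isotropic. A twist fixes $e$ and has infinite order on $\NS(X)$. Since $e^\perp/e$ is negative definite, a power of the twist acts trivially on it. This power $\tau$ acts on $\NS(X)_\R$ as a non-trivial Eichler transvection. We fix such a $\tau\in\Gamma$ with non-isotrivial fibration and let
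\[
\T=\{\gamma^{-1}\tau^m\gamma:\gamma\in\Gamma,\ m\neq0\}.
\]
Each $f=\gamma^{-1}\tau^m\gamma$ is a twist, with fibration $\pi_f=\pi\circ\gamma$ and class $e_f=\gamma^*e$. The operator $f^*$ is unipotent on $\NS(X)_\R$, and there is $c_f>0$ such that
\begin{equation}\label{eq:eichler}
(f^*-1)^2v=c_f\,q(v,e_f)\,e_f\qquad\text{for all }v\in\NS(X)_\R.
\end{equation}
We call $g,h\in\T$ \emph{transverse} if $e_g$ and $e_h$ are not proportional, or equivalently if $q(e_g,e_h)>0$. A finite index subgroup of $\Gamma$ contains a power of each element of $\T$, and so it contains transverse pairs.

\begin{fact}\label{fact:transverse}
If $g,h\in\T$ are transverse, then $(\pi_g,\pi_h)$ is an immersion on a dense Zariski open subset of $X$, and the twists $h^{-k}gh^k$, $k\in\Z$, are pairwise transverse.
\end{fact}
Indeed, $\int_X(e_g+e_h)^{2n}>0$, so $(\pi_g,\pi_h)$ is generically finite. Moreover, no non-trivial power of the unipotent operator $h^*$ preserves $\R e_g$, by~\eqref{eq:eichler}.

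\subsection{Betti coordinates}\label{sec:betti}
Let $f\in\T$. Let $B^\circ$ be the set of smooth points of $B$ over which $\pi_f$ is smooth. Over $B^\circ$, the fibration is a torsor under an abelian scheme $\A$, and $f$ is the translation by an algebraic section $t$. Over a ball $U\subset B^\circ$, a basis of $H_1(\A_b,\Z)$ identifies every $\A_b$ with $\R^{2n}/\Z^{2n}$. This gives a real analytic action $z\mapsto z+v$ of $\R^{2n}/\Z^{2n}$ on $\pi_f^{-1}(U)$, and
\[
f(z)=z+\beta(\pi_f(z))
\]
for a real analytic map $\beta\colon U\to\R^{2n}$ called the \emph{Betti map}. We also write $\beta$ for $\beta\circ\pi_f$.

Let $\varphi\colon M\to\pi_f^{-1}(U)$ be a real analytic map from a connected manifold. We set
\[
\Lambda(\varphi)=\{\lambda\in\Z^{2n}:\lambda\cdot(\beta\circ\varphi)\text{ is a rational constant}\},\qquad \ell_f(\varphi)=\Lambda(\varphi)^\perp\subset\R^{2n}.
\]
A point $u\in M$ is \emph{$f$-generic} if $\lambda\cdot\beta(\varphi(u))\notin\Q$ for every $\lambda\in\Z^{2n}\setminus\Lambda(\varphi)$. The other points form a countable union of proper analytic subsets $\{\lambda\cdot(\beta\circ\varphi)=c\}$, so generic points are dense. When $\varphi$ is an inclusion, we write $\ell_f(M)$.

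\begin{fact}\label{fact:kronecker}
With this notation, the following hold.
\begin{enumerate}
\item The closure of the $f$-orbit of $\varphi(u)$ is a finite union of cosets of a subtorus. The Lie algebra of this subtorus lies in $\ell_f(\varphi)$, with equality if and only if $u$ is $f$-generic.
\item A closed $f$-invariant set that contains $\varphi(M)$ contains $\varphi(M)+\ell_f(\varphi)$.
\item There is $m\geq1$ such that $f^m(\varphi(u))\in\varphi(u)+\ell_f(\varphi)$ for all $u\in M$.
\end{enumerate}
\end{fact}
The first item is Kronecker's theorem, and the second follows by density of generic points. For the third, note that $\Lambda(\varphi)$ is a primitive sublattice, and take for $m$ a common denominator of the constants attached to one of its bases.

We use two results about Betti maps.

\begin{thm}\label{thm:betti}\leavevmode
\begin{enumerate}
\item \textup{(Amerik--Cantat~\cite{AC})} The Betti map of a twist has rank $2n$ on a dense open subset of $U$.
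\item \textup{(Gao~\cite{Gao})} Consider a section of an abelian scheme over a smooth irreducible quasi-projective complex variety. If its Betti map is an immersion at some point, then its local Betti maps have discrete fibers over a dense Zariski open subset of the base.
\end{enumerate}
\end{thm}
In the language of~\cite{Gao}, the positive-dimensional fibers lie in the degeneracy locus. This locus is Zariski closed, and it is proper when the Betti map has maximal rank. The second statement is also a special case of the Zariski closedness of Betti strata proved in~\cite{GZ}. We denote by $B_f^*\subset B^\circ$ an open set provided by Theorem~\ref{thm:betti}.

\subsection{Periods and monodromy}\label{sec:periods}
Let $H$ be the local system $H_1(\A_b,\C)$ and let $G_H$ be the identity component of the Zariski closure of its monodromy group. The next lemma is the only place where non-isotriviality is used. The argument is Voisin's~\cite{Voi}.

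\begin{lem}\label{lem:no-fixed-part}
The group $G_H$ is semisimple and fixes no non-zero vector of $H$.
\end{lem}
\begin{proof}
Semisimplicity is a theorem of Deligne~\cite[Section~4.2]{Del71}. Write $H=H^{G_H}\oplus H'$, where $H'$ is the sum of the non-trivial irreducible submodules. This splitting is invariant under monodromy and orthogonal for the polarization. If both summands were non-zero, then the monodromy invariant part of $H^2(\A_b,\C)$ would have dimension at least two. By the global invariant cycle theorem~\cite[Section~4.1]{Del71}, that part is the image of $H^2(X,\C)$, which has dimension one~\cite{Mat}. Finally, if $H=H^{G_H}$, then the monodromy is finite and the fibration is isotrivial.
\end{proof}

Shrink $B_f^*$ so that $t$ does not vanish on it. The relative homology $H_1(\A_b,\{0,t(b)\};\C)$ is then a local system, which is an extension of the trivial local system $\C$ by $H$. The relative de Rham cohomology is an algebraic vector bundle whose Gauss--Manin connection has regular singularities~\cite{Del70}. After shrinking $B_f^*$ again, we trivialize it by a basis that starts with $n$ translation invariant $1$-forms. Integrate this basis over a basis of $H_1(\A_b,\Z)$ and over the path from $0$ to $t(b)$ given by $\beta$. We obtain an invertible \emph{period matrix} $\Phi$ of size $2n+1$, which satisfies an algebraic system $d\Phi=\Omega\Phi$ with regular singularities. The first $n$ rows of $\Phi$ have the form $(P\,|\,w)$ with $w=P\beta$. Since $\beta$ is real,
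\begin{equation}\label{eq:betti-periods}
\beta=\begin{pmatrix}P\\ \overline P\end{pmatrix}^{-1}\begin{pmatrix}w\\ \overline w\end{pmatrix}.
\end{equation}

We recall two general facts. For an integrable algebraic system with regular singularities on a smooth irreducible variety $Z$, the entries of a fundamental matrix generate an extension of $\C(Z)$ whose transcendence degree is the dimension of the Zariski closure of the monodromy group. This is \emph{Schlesinger's density theorem}, see~\cite{Kat}. Secondly, for a dominant morphism $Z'\to Z$ of smooth irreducible varieties, the image of $\pi_1Z'$ has finite index in $\pi_1Z$.

\subsection{Real algebraic subsets}\label{sec:real-sets}
Let $\overline X$ be the conjugate variety, which has the same points as $X$ and the opposite complex structure. The group $\Aut(X)$ acts diagonally on $X\times\overline X$. For $S\subset X$, we let $S_\C$ be the Zariski closure of $\{(x,x):x\in S\}$ in $X\times\overline X$. The set $S$ is \emph{real algebraic} if $S=\{x:(x,x)\in S_\C\}$, and it is \emph{irreducible} if $S_\C$ is. Real algebraic sets are the closed sets of the \emph{$\R$-Zariski} topology. If $S$ is semi-algebraic, then $\dim_\R S=\dim_\C S_\C$. Moreover, $S$ has finitely many connected components, and these components and their closures are semi-algebraic~\cite{BCR}.

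Let $S$ be real algebraic and irreducible, of dimension $d$. The points of $S$ at which $S_\C$ is smooth form a real analytic manifold $S^{\mathrm{reg}}$ of dimension $d$. Every non-empty open subset of $S^{\mathrm{reg}}$ is $\R$-Zariski dense in $S$. If $\varphi\colon M\to X$ is real analytic and $M$ is connected, then the $\R$-Zariski closure of $\varphi(M)$ is irreducible, and it does not change when $M$ is replaced by a non-empty open subset.

\begin{defn}
An irreducible real algebraic set $S\subset X$ is \emph{admissible} if it is Zariski dense in $X$ and its stabilizer $\Gamma_S$ has finite index in $\Gamma$. We then write $\T_S=\T\cap\Gamma_S$.
\end{defn}

\section{Transversality via Betti maps}\label{sec:transversality}

\subsection{Overview}
We show that the generic tori of two transverse twists define a local product structure on every admissible set (Sections~\ref{sec:local} and~\ref{sec:boxes}). This restricts the dimension of admissible sets (Section~\ref{sec:dimensions}).

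\subsection{Local transversality}\label{sec:local}
Through the torus action, we view the elements of $\ell_f(M)$ as vector fields tangent to the fibers of $\pi_f$.

\begin{lem}\label{lem:count}
Let $g,h\in\T$. Let $M\subset X$ be a connected real analytic submanifold of dimension $d$ that lies over a ball of $B_g^*$ and over a ball of $B_h^*$. Assume that $\pi_g$ and $\pi_h$ have constant rank on $M$, that $(\pi_g,\pi_h)$ is an immersion on $M$, and that $\ell_g(M)$ and $\ell_h(M)$ are tangent to $M$. Then both ranks equal $d/2$, and $\ell_f(M)=\ker(d\pi_f|_{TM})$ for $f\in\{g,h\}$.
\end{lem}
\begin{proof}
Let $r_f$ be the rank of $\pi_f$ on $M$. Locally, $\pi_f$ maps $M$ onto a submanifold of dimension $r_f$, on which $\beta$ has discrete fibers. So $\beta|_M$ has rank $r_f$ at some point. Its differential takes values in $\ell_f(M)$, and $\ell_f(M)\subset\ker(d\pi_f|_{TM})$ by assumption. Therefore
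\[
r_f\leq\dim\ell_f(M)\leq d-r_f.
\]
On the other hand, $d\leq r_g+r_h$ because $(\pi_g,\pi_h)$ is an immersion. All these inequalities must be equalities.
\end{proof}

In the situation of Lemma~\ref{lem:count}, every point of $M$ has a neighborhood $Q\cong I\times J$ in $M$, with $I$ and $J$ balls of $\R^{d/2}$, such that the fibers of $\pi_g|_Q$ are the slices $\{u\}\times J$ and the fibers of $\pi_h|_Q$ are the slices $I\times\{v\}$. We take $Q$ relatively compact in a larger chart of this kind and call it a \emph{box} for $(g,h)$. The slice $\{u\}\times J$ through a point $z$ is an open subset of the torus $z+\ell_g(Q)$, and similarly for $h$. Being $g$-generic in $Q$ only depends on $u$, and being $h$-generic only depends on $v$.

\subsection{Admissible sets}\label{sec:boxes}
Let $S$ be admissible of dimension $d$ and let $g,h\in\T_S$ be transverse. We define $S_{g,h}$ as the set of points of $S^{\mathrm{reg}}$ that lie over $B_g^*$ and $B_h^*$, at which $\pi_g|_S$ and $\pi_h|_S$ have maximal rank, and at which $(\pi_g,\pi_h)$ is an immersion of $X$. It is $\R$-Zariski open in $S$. It is non-empty by Fact~\ref{fact:transverse}, since $S$ is Zariski dense. When $S=X$, it is the complement of a proper complex subvariety, so it is connected.

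The set $S$ is closed and invariant under $g$ and $h$. By Fact~\ref{fact:kronecker}(2), Lemma~\ref{lem:count} applies to small connected open subsets of $S_{g,h}$. So $S_{g,h}$ is covered by boxes.

\begin{defn}
A point of $S\cap\pi_g^{-1}(B^\circ)$ is \emph{$g$-irrational} if the closure of its $g$-orbit has dimension $d/2$.
\end{defn}
By Fact~\ref{fact:kronecker}(1), the $g$-irrational points of a box are exactly its $g$-generic points. The next lemma is the step from an irrational point to an open set, as in~\cite{CL,BFM}.

\begin{lem}\label{lem:open}
If a box $Q\subset S_{g,h}$ contains a $g$-irrational point $z$, then the closure of the $\langle g,h\rangle$-orbit of $z$ contains $Q$.
\end{lem}
\begin{proof}
The closure contains the slice $\{u\}\times J$ through $z$. For a dense set of $v\in J$, the point $(u,v)$ is $h$-irrational, and then the closure contains $I\times\{v\}$.
\end{proof}

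\begin{cor}\label{cor:components}
If $F\subset S$ is closed and $\langle g,h\rangle$-invariant, then the interior of $F\cap S_{g,h}$ in $S_{g,h}$ is a union of connected components of $S_{g,h}$.
\end{cor}
\begin{proof}
Irrational points are dense in every box. By Lemma~\ref{lem:open}, a box that meets the interior is contained in it. The interior is thus closed in $S_{g,h}$.
\end{proof}

\subsection{Possible dimensions}\label{sec:dimensions}

\begin{lem}\label{lem:dimensions}
The dimension $d$ of an admissible set $S$ is even and satisfies $2n\leq d\leq4n$. If the very general fiber of $\pi$ is simple, then $d\in\{2n,4n\}$.
\end{lem}
\begin{proof}
The dimension is even by Lemma~\ref{lem:count}, and $d\geq 2n$ because $S_\C$ projects onto $X$.

Assume that the very general fiber is simple. A box is Zariski dense in $X$, so by Baire's theorem it contains a $g$-irrational point $z$ such that $\A_b$ is simple, where $b=\pi_g(z)$. Let $O$ be the $g$-orbit of $z$. Then $O_\C$ is a coset of an algebraic subgroup of $\A_b\times\overline{\A_b}$. Its dimension is at least $d/2$, which is the dimension of the closure of $O$. It is at most $d/2$, which is the dimension at $(z,z)$ of the fiber of $S_\C$ over $(b,b)$. An algebraic subgroup of a product of two simple abelian varieties of dimension $n$ has dimension $0$, $n$, or $2n$.
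\end{proof}

\section{Algebraicity of orbit closures: preliminaries}\label{sec:preliminaries}

\subsection{Overview}
This section provides the tools that produce irrational points. We prove a transcendence lemma (Section~\ref{sec:ax}) and apply it to the periods of several fibrations (Section~\ref{sec:irrational}). We then state our substitute for Selberg's Lemma (Section~\ref{sec:selberg}).

\subsection{An Ax--Schanuel lemma}\label{sec:ax}
The following statement is a weak form of the Ax--Schanuel theorem of Bl\'azquez-Sanz--Casale--Freitag--Nagloo~\cite{BCFN}; see also~\cite{BT}. We include a proof, which follows their method.

\begin{lem}\label{lem:ax}
Let $\Psi$ be a local fundamental matrix, of size $m$, of an integrable algebraic system $d\Psi=\Omega\Psi$ on a smooth irreducible variety $Z$. Let $\g$ be the Lie algebra of the Zariski closure of the monodromy group, and assume that $\g=[\g,\g]$. Let $M$ be a connected real analytic submanifold of the domain of $\Psi$ which is Zariski dense in $Z$. Then the Zariski closure $V\subset Z\times\GL_m$ of the graph of $\Psi|_M$ satisfies $\dim V\geq\dim\g$.
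\end{lem}
\begin{proof}
The variety $V$ is irreducible, and every non-empty open piece of the graph is Zariski dense in it. Denote by $y$ the coordinate on $\GL_m$ and consider the algebraic form $\omega=y^{-1}dy-y^{-1}\Omega y$. With $u=\Psi^{-1}y$, we have $\omega=u^{-1}du$. So $d\omega=-\omega\wedge\omega$, and $\omega$ vanishes on the graph of $\Psi$.

Restrict $\omega$ to $V$ and choose entries $\omega_1,\ldots,\omega_r$ that form a basis, over $\C(V)$, of the span of all its entries. Write $\omega=\sum E_i\omega_i$, where the $E_i$ are matrices of rational functions. Let $V'\subset V$ be a smooth dense Zariski open subset on which the $E_i$ are regular and the $\omega_i$ are pointwise independent. Since $d\omega=-\omega\wedge\omega$, the forms $d\omega$ and $d\omega_i$ are combinations of the $\omega_j\wedge\omega_k$. The same is then true of $\sum dE_i\wedge\omega_i$. Contracting with a vector $\xi\in\ker\omega$ gives $dE_i(\xi)=0$ for every $i$. So the $E_i$ are constant on an open piece of the graph, and hence on $V$.

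It follows that $\h=\omega(T_vV')$ does not depend on $v\in V'$. It is a Lie algebra, again because $d\omega=-\omega\wedge\omega$. Let $L\subset\GL_m$ be the corresponding connected Lie subgroup. Continue $u$ along paths in $V'$, starting from a point of the graph, where $u=1$. As $u^{-1}du$ takes values in $\h$, all the values of $u$ lie in $L$. Hence $L$ contains the monodromy of $\Psi$ along every loop in $V'$. Since $V'\to Z$ is dominant, $L$ contains a finite index subgroup of the monodromy group. So the algebraic hull of $\h$ contains $\g$. A Lie algebra and its algebraic hull have the same derived algebra~\cite[Section~7.9]{Bor}. We conclude that $\g=[\g,\g]\subset\h$, and $\dim\g\leq\dim\h\leq\dim V$.
\end{proof}

\subsection{Irrational points}\label{sec:irrational}

\begin{prop}\label{prop:irrational}
Let $S$ be admissible of dimension $d$ and let $g_0,\ldots,g_d\in\T_S$ be pairwise transverse. Outside a countable union of proper real algebraic subsets of $S$, every point of $S$ is $g_i$-irrational for at least one index $i$.
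\end{prop}
\begin{proof}
We write $\pi_i$, $B_i^*$, $\beta_i$, $\Phi_i$ for the objects attached to $g_i$. Cover $\bigcap_{i\neq j}S_{g_i,g_j}$ by countably many small connected open sets. In each of them, the points that are irrational for no $g_i$ form a countable union of analytic sets
\begin{equation}\label{eq:resonance}
\{\lambda_0\cdot\beta_0=c_0\}\cap\cdots\cap\{\lambda_d\cdot\beta_d=c_d\},
\end{equation}
where none of the $d+1$ equations holds identically. Each set~\eqref{eq:resonance} is a countable union of connected real analytic submanifolds $M$. It is enough to show that no such $M$ is $\R$-Zariski dense in $S$. Assume that one of them is.

Let $Z_i$ be the smooth locus of $(\pi_i\times\pi_i)(S_\C)\cap(B_i^*\times\overline{B_i^*})$. It has dimension $d/2$ by Lemma~\ref{lem:count}. Let $Z\subset S_\C$ be a smooth dense Zariski open subset that maps into every $Z_i$. For $i\neq j$, the map $Z\to Z_i\times Z_j$ is generically an immersion, so it is dominant. After shrinking $M$, we may view it as a Zariski dense subset of $Z$. Near $M$, the matrix
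\[
\Psi_i(x,x')=\operatorname{diag}\big(\Phi_i(\pi_i(x)),\ \overline{\Phi_i(\pi_i(x'))}\big)
\]
is holomorphic on $Z$. It is a fundamental matrix of an algebraic system with regular singularities, pulled back from $Z_i$. Put $\Psi=\operatorname{diag}(\Psi_0,\ldots,\Psi_d)$. Let $\g_i$ and $\g\subset\bigoplus\g_i$ be the Lie algebras of the Zariski closures of the monodromy groups of $\Psi_i$ and $\Psi$.

\begin{claim}\label{claim:perfect}
We have $\g_i=[\g_i,\g_i]$.
\end{claim}
\begin{proofclaim}
The algebra $\g_i$ acts on a sum of two extensions of $\C$ by $H$. Let $\mathfrak s$ be its image in $\mathfrak{gl}(H)\oplus\mathfrak{gl}(H)$. Since $Z$ dominates both $B_i^*$ and $\overline{B_i^*}$, each of the two projections of $\mathfrak s$ is the Lie algebra of $G_H$. By Lemma~\ref{lem:no-fixed-part}, $\mathfrak s$ is semisimple and has no non-zero invariant vector in $H\oplus H$. The kernel $\mathfrak u$ of $\g_i\to\mathfrak s$ is an $\mathfrak s$-submodule of $\operatorname{Hom}(\C,H)^{\oplus2}=H\oplus H$. Hence $[\g_i,\mathfrak u]=\mathfrak u$, and the claim follows.
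\end{proofclaim}

\begin{claim}\label{claim:product}
We have $\g=\bigoplus\g_i$.
\end{claim}
\begin{proofclaim}
This is Ribet's argument~\cite{Rib}. Because $Z\to Z_i\times Z_j$ is dominant, $\g$ surjects onto $\g_i\oplus\g_j$ for $i\neq j$. Fix $i$. For every $j\neq i$, the ideal $\ker(\g\to\g_j)$ surjects onto $\g_i$. An iterated bracket of all these ideals lies in their intersection, and it still surjects onto $\g_i$ by Claim~\ref{claim:perfect}. So $\g$ contains the summand $\g_i$.
\end{proofclaim}

Let $V$ and $V_i$ be the Zariski closures of the graphs of $\Psi|_M$ and $\Psi_i|_M$. By Schlesinger's density theorem, the Zariski closure of the whole graph of $\Psi_i$ has dimension $d+\dim\g_i$, and it is irreducible. By~\eqref{eq:betti-periods}, the equation $\lambda_i\cdot\beta_i=c_i$ is a polynomial equation in the entries of $\Psi_i$. It holds on $M$ but not identically. Therefore $\C(V_i)$ has transcendence degree at most $\dim\g_i-1$ over $\C(Z)$. These fields generate $\C(V)$, so
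\[
\dim V\leq d+\sum_{i=0}^d(\dim\g_i-1)=\dim\g-1.
\]
This contradicts Lemma~\ref{lem:ax}, which applies by Claims~\ref{claim:perfect} and~\ref{claim:product}.
\end{proof}

\subsection{Periods of subvarieties}\label{sec:selberg}
Selberg's Lemma bounds the order of torsion elements in a finitely generated linear group. We need a similar bound for the periods of the subvarieties through a given point. The method goes back to Bass--Lubotzky~\cite{BL}, and it was applied to periods of subvarieties by Bell--Ghioca--Tucker~\cite{BGT}.

\begin{lem}\label{lem:selberg}
Let $\Delta$ be a finitely generated group of automorphisms of a smooth projective complex variety $W$. Let $D\subset W$ be Zariski closed and let $w\in W\setminus D$. There is a finite index subgroup $\Delta_1\subset\Delta$ such that every $\gamma\in\Delta_1$ has the following properties:
\begin{enumerate}
\item $\gamma(w)\notin D$;
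\item if $Y\ni w$ is an irreducible subvariety and $\gamma^m(Y)=Y$ for some $m\geq1$, then $\gamma(Y)=Y$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose a finitely generated ring $R\subset\C$ over which $W$ has a smooth projective model, such that $\Delta$ acts on this model and $w$ is a section disjoint from $D$. By~\cite{Cas}, $R$ embeds into $\Z_p$ for some prime $p\geq3$. We extend this embedding to a field isomorphism $\C\cong\C_p$. Let $\Delta_1$ be the kernel of the action of $\Delta$ on the finite set $W(\Z/p^2)$. For $\gamma\in\Delta_1$, the points $\gamma(w)$ and $w$ have the same reduction modulo $p$, which proves~(1).

Take \'etale coordinates $z$ over $\Z_p$ centered at $w$, and put $z=p\zeta$. In the coordinates $z$, the map $\gamma$ is given by power series over $\Z_p$. In the coordinates $\zeta$, it is therefore given by power series that converge on the polydisc $|\zeta|\leq1$, and that are congruent to $\zeta$ modulo $p$ by the choice of $\Delta_1$. For such a map, Poonen's theorem~\cite{Poo} provides a power series $\Theta(\zeta,k)$, convergent for $|\zeta|,|k|\leq1$ and with integral coefficients, such that $\Theta(\zeta,k)=\gamma^k(\zeta)$ for all integers $k\geq0$.

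Let $y\in Y(\C_p)$ lie in the polydisc. Evaluate a local equation of $Y$ at $\Theta(y,k)$. We get a convergent power series in $k$ that vanishes at all the positive multiples of $m$, so it vanishes identically. Hence $\gamma(y)\in Y$. Such points $y$ form a non-empty $p$-adic open subset of $Y(\C_p)$, which is Zariski dense since $Y$ is irreducible. This proves~(2).
\end{proof}

\section{Algebraicity of orbit closures: the proof}\label{sec:proof}

\subsection{Overview}
We prove the following precise form of Theorem~\ref{A}.

\begin{thm}\label{thm:orbits}
Assume that $\Gamma x$ is Zariski dense. There are an admissible set $S$ and a transverse pair $g,h\in\T_S$ such that $\overline{\Gamma_Sx}$ is the closure of a union of connected components of $S_{g,h}$.
\end{thm}

The closure of $\Gamma x$ is a finite union of translates of $\overline{\Gamma_Sx}$. It is therefore semi-algebraic of pure dimension $d=\dim S$, and Lemma~\ref{lem:dimensions} gives the possible values of $d$. If $d=4n$, then $S=X$ and $S_{g,h}$ is connected and dense. So Theorem~\ref{A} follows from Theorem~\ref{thm:orbits}.

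\subsection{Plan of the proof and notation}
The group $\Gamma$ permutes the irreducible components of the $\R$-Zariski closure of $\Gamma x$. Each component contains an orbit point that lies in no other component. So the permutation action is transitive and every orbit point lies in exactly one component. Let $S$ be the component of $x$. It is admissible, and the orbit of $x$ under any finite index subgroup of $\Gamma_S$ is $\R$-Zariski dense in $S$. We write
\[
F=\overline{\Gamma_Sx}\subset S.
\]
Pick transverse $g,h\in\T_S$. After moving $x$ in its $\Gamma_S$-orbit, we may assume that $x\in S_{g,h}$.

Apply Lemma~\ref{lem:selberg} to $\Delta=\Aut(X)$ acting on $W=X\times\overline X$, with $w=(x,x)$. We take for $D$ the set of pairs whose first entry is mapped outside $B^\circ$ by $\pi_g$ or by $\pi_h$. Put $\Gamma_1=\Gamma_S\cap\Delta_1$, and choose $k\geq1$ such that $g^k,h^k\in\Gamma_1$. Let $\T_1$ be the set of $\Gamma_1$-conjugates of $g^k$ and $h^k$, and let $N$ be the normal subgroup of $\Gamma_1$ that they generate. By Lemma~\ref{lem:selberg}(1), $\pi_f(x)\in B^\circ$ for every $f\in\T_1$.

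We first construct an analytic germ at $x$ inside $F$ that is $\R$-Zariski dense in $S$ (Section~\ref{sec:germ}). We then choose an irrational point on it (Section~\ref{sec:choose}).

\subsection{A dense germ in the orbit closure}\label{sec:germ}

\begin{lem}\label{lem:germ}
There is a real analytic map $\varphi$ from a ball around $0\in\R^r$ to $X$, with $\varphi(0)=x$, whose image lies in $F$ and is $\R$-Zariski dense in $S$.
\end{lem}
\begin{proof}
Consider all the real analytic maps from balls to $X$ with $\varphi(0)=x$ and with image in $F$. The constant map is one of them. Choose $\varphi$ such that the $\R$-Zariski closure $Y$ of its image has maximal dimension. Then $Y$ is irreducible and $x\in Y\subset S$. We have to show that $Y=S$.

\begin{claim}\label{claim:invariant}
For every $\gamma\in\Gamma_1$, the set $\gamma(Y)$ is $N$-invariant.
\end{claim}
\begin{proofclaim}
Let $f\in\T_1$. Shrink the domain of $\varphi$ so that Fact~\ref{fact:kronecker} applies. The map $(u,v)\mapsto\varphi(u)+v$, with $v\in\ell_f(\varphi)$, is real analytic and takes values in $F$. The $\R$-Zariski closure of its image is irreducible and contains $Y$, so it equals $Y$ by maximality. Fact~\ref{fact:kronecker}(3) now gives $f^m(Y)=Y$ for some $m\geq1$. Lemma~\ref{lem:selberg}(2), applied to $Y_\C$, improves this to $f(Y)=Y$. So $Y$ is $N$-invariant, and so is $\gamma(Y)$ because $N$ is normal in $\Gamma_1$.
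\end{proofclaim}

The varieties $X$ and $\overline X$ have the same divisors, and we use this to identify $\NS(\overline X)$ with $\NS(X)$. For $v\in\NS(X)_\R$, let $\tilde v$ be the sum of its two pull-backs to $X\times\overline X$. We fix a very ample class $a$ and embed $X\times\overline X$ in a projective space using $\tilde a$.

\begin{claim}\label{claim:degree}
The degrees of the varieties $\gamma(Y_\C)$, $\gamma\in\Gamma_1$, are bounded.
\end{claim}
\begin{proofclaim}
The degree of $\gamma(Y_\C)$ is $\delta(\gamma^*a)$, where $\delta$ is the polynomial $\delta(v)=\tilde v^{\dim Y}\cdot Y_\C$ on $\NS(X)_\R$. By Claim~\ref{claim:invariant}, $\delta$ is invariant under the unipotent operators $f^*$, $f\in\T_1$. It is thus invariant under the connected Lie group $L$ generated by the unipotent one-parameter groups through them.

Let $E$ be the span of the classes $e_f$, $f\in\T_1$. It is $\Gamma_1$-invariant and contains the positive vector $e_g+e_h$. So $E$ is Lorentzian and $E^\perp$ is negative definite. Being generated by unipotent elements, $L$ acts trivially on $E^\perp$.

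The group $L$ acts irreducibly on $E$. Indeed, a non-zero invariant subspace of $E$ is not orthogonal to all the $e_f$, so it contains one of them by~\eqref{eq:eichler}. Two non-proportional classes $e_f$ are never orthogonal, so~\eqref{eq:eichler} shows that it contains all of them. The only connected Lie subgroup of the Lorentz group $\SO^0(E)$ that acts irreducibly on $E$ is $\SO^0(E)$ itself~\cite{DO}. Hence $L=\SO^0(E)$.

As $\gamma$ ranges over $\Gamma_1$, the $E$-component of $\gamma^*a$ stays on one sheet of a hyperboloid of positive vectors, which is a single $L$-orbit. The $E^\perp$-component stays bounded. Therefore $\delta(\gamma^*a)$ is bounded.
\end{proofclaim}

Assume for the sake of contradiction that $Y\neq S$. Let $m$ be a bound for the degrees in Claim~\ref{claim:degree}, and let $\mathcal V$ be the space of forms of degree $m$ modulo those that vanish on $S_\C$. A variety of degree at most $m$ is cut out set-theoretically by forms of degree $m$. So each $\gamma(Y_\C)$ lies in the zero set of a non-zero element of $\mathcal V$. The set
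\[
\{(z,[P])\in S_\C\times\mathbb P(\mathcal V):P\text{ vanishes on the $N$-orbit of }z\}
\]
is Zariski closed, and so is its projection to $S_\C$. By Claim~\ref{claim:invariant}, this projection contains the Zariski dense set $\Gamma_1w$. It follows that no $N$-orbit is Zariski dense in $S_\C$.

However, boxes contain irrational points, and irrationality is not affected by passing to $g^k$ and $h^k$. By Lemma~\ref{lem:open}, the closure of some $N$-orbit contains a box. That orbit is $\R$-Zariski dense in $S$, which is a contradiction.
\end{proof}

\subsection{Choosing a point}\label{sec:choose}
Let $\varphi$ be given by Lemma~\ref{lem:germ} and let $Q\subset S_{g,h}$ be a box around $x$. By Fact~\ref{fact:transverse}, there are pairwise transverse twists $g_0,\ldots,g_d\in\T_S$. The preimage under $\varphi$ of a proper real algebraic subset of $S$ is a proper analytic subset of the ball. By Proposition~\ref{prop:irrational} and Baire's theorem, there is a point $z\in Q$ in the image of $\varphi$ that lies in every $S_{g_i,g_j}$ and is $g_i$-irrational for some $i$.

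\subsection{Finishing the proof}
Since $z\in F$, Lemma~\ref{lem:open} applied to a pair $(g_i,g_j)$ shows that $F$ contains a neighborhood of $z$ in $S^{\mathrm{reg}}$. By Corollary~\ref{cor:components}, $F$ contains $Q$. So $x$ belongs to the interior $O$ of $F\cap S^{\mathrm{reg}}$ in $S^{\mathrm{reg}}$. The set $O$ is $\Gamma_S$-invariant, hence dense in $F$. As $S_{g,h}$ is open and dense in $S^{\mathrm{reg}}$, we conclude that $F$ is the closure of $O\cap S_{g,h}$. This set is a union of components of $S_{g,h}$ by Corollary~\ref{cor:components}, and Theorem~\ref{thm:orbits} is proved.\qed

\section{Invariant measures}\label{sec:measures}

\subsection{Overview}
We describe invariant measures inside a box (Section~\ref{sec:measure-box}) and deduce Theorem~\ref{B} (Section~\ref{sec:measure-proof}). We then record what remains true for isotrivial fibrations (Section~\ref{sec:isotrivial}).

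\subsection{Measures in a box}\label{sec:measure-box}
For surfaces, the following argument appears in~\cite{Can,CD-inv}.

\begin{lem}\label{lem:density}
Let $Q$ be a box for $(g,h)$. Let $\mu$ be a finite $\langle g,h\rangle$-invariant measure on $X$ such that $\mu$-almost every point of $Q$ is $g$-generic and $h$-generic in $Q$. Then $\mu|_Q$ is zero or has a positive real analytic density. Any two such measures are proportional on $Q$.
\end{lem}
\begin{proof}
Disintegrate $\mu$ along $\pi_g$. Almost every conditional measure is invariant under the translation $g$, and hence under the closed subgroup that it generates. On the fibers through $g$-generic points of $Q$, it is therefore invariant under $\ell_g(Q)$. Its restriction to the slice $\{u\}\times J$ is then a multiple of the Haar measure. The same holds for $h$. So there are positive analytic functions $A_1,A_2$, which only depend on $Q$, and measures $\nu_1,\nu_2$ such that
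\[
\mu|_Q=A_1(u,v)\,d\nu_1(u)\,dv=A_2(u,v)\,du\,d\nu_2(v).
\]
Projecting to $I$ and $J$ shows that $\nu_1=\psi_1\,du$ and $\nu_2=\psi_2\,dv$ for some measurable functions, with $A_1\psi_1=A_2\psi_2$ almost everywhere. For almost every $v_0\in J$, the density of $\mu|_Q$ is thus almost everywhere equal to
\[
\psi_2(v_0)\,\frac{A_1(u,v)\,A_2(u,v_0)}{A_1(u,v_0)}.
\]
Given two measures, we can use the same $v_0$ for both.
\end{proof}

\subsection{The classification}\label{sec:measure-proof}
We call a finite measure on an admissible set $S$ \emph{diffuse} if it vanishes on every proper real algebraic subset of $S$.

\begin{thm}\label{thm:measures}\leavevmode
\begin{enumerate}
\item An ergodic $\Gamma$-invariant probability measure $\mu$ with Zariski dense support is carried by the finitely many translates of an admissible set $S$, and $\mu|_S$ is diffuse.
\item Let $S$ be admissible and let $g,h\in\T_S$ be transverse. On each connected component of $S_{g,h}$, a diffuse $\Gamma_S$-invariant measure is zero or has a positive real analytic density, and any two such measures are proportional.
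\end{enumerate}
\end{thm}
\begin{proof}
Let $S$ be an irreducible real algebraic set of minimal dimension with $\mu(S)>0$. Its proper real algebraic subsets are null. Distinct translates of $S$ have the same mass and meet in null sets, so there are finitely many of them. By ergodicity, their union has full measure and contains the support of $\mu$. Hence $S$ is Zariski dense, which proves~(1).

Let $\nu$ be a measure as in~(2) and let $d=\dim S$. Let $R\subset S$ be the Borel set of points that are not $g$-irrational. Then $h^{-k}(R)$ is the set of points that are not irrational for $h^{-k}gh^k$. These twists are pairwise transverse. By Proposition~\ref{prop:irrational}, $\nu$-almost every point belongs to at most $d$ of the sets $h^{-k}(R)$. Therefore
\[
\sum_{k\in\Z}\nu(h^{-k}(R))\leq d\,\nu(S).
\]
All the terms equal $\nu(R)$, so $\nu(R)=0$. The same holds with $g$ and $h$ exchanged. Lemma~\ref{lem:density} now applies to every box of $S_{g,h}$, and~(2) follows by connectedness.
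\end{proof}

This implies Theorem~\ref{B}. The support of $\mu$ is the closure of almost every orbit, by ergodicity. Two ergodic measures with the same Zariski dense support have positive densities on a common box, so they are not mutually singular and must be equal. If $d=4n$, then $S_{g,h}$ is connected and the volume is diffuse and invariant, so $\mu$ is proportional to it.

\subsection{Isotrivial fibrations}\label{sec:isotrivial}
Sections~\ref{sec:cohomology} and~\ref{sec:betti} and Lemmas~\ref{lem:count} and~\ref{lem:density} hold for every twist. They give an analytic version of Theorem~\ref{B} without the assumption on the fibration.

\begin{prop}
Let $\Gamma\subset\Aut(X)$ contain two transverse twists $g$ and $h$, whose fibrations may be isotrivial. Let $\mu$ be an ergodic invariant probability measure with Zariski dense support. Then $\mu$ is carried by the translates of an even-dimensional real analytic submanifold, on which it has a positive real analytic density.
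\end{prop}
\begin{proof}
Arguing as in Theorem~\ref{thm:measures}(1) with complex subvarieties, we see that $\mu$ vanishes on every proper subvariety. Let $M$ be a connected real analytic submanifold of minimal dimension with $\mu(M)>0$. Its proper analytic subsets are null. After shrinking $M$, we may assume that it satisfies the hypotheses of Lemma~\ref{lem:count}, except possibly the tangency of $\ell_g(M)$ and $\ell_h(M)$.

Almost every point of $M$ is $g$-generic. So the conditional measures of $\mu$ on the fibers of $\pi_g$ through these points are averages of Haar measures on tori $z+\ell_g(M)$. The set of points of $M$ at which $\ell_g(M)$ is not tangent to $M$ meets each of these tori in a Haar null set, so it is $\mu$-null. Its complement in $M$ is an analytic subset of positive measure, hence all of $M$. The same holds for $h$. Now apply Lemma~\ref{lem:density} to a box of positive measure. The translates of that box carry $\mu$ by ergodicity.
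\end{proof}

\section{Real structures}\label{sec:real}

\subsection{Overview}
We identify the admissible sets of dimension $2n$ with real loci (Section~\ref{sec:loci}), and we end with examples (Section~\ref{sec:examples}).

\subsection{From correspondences to involutions}\label{sec:loci}
In this subsection we assume that some ample class $a\in\NS(X)$ lies in the span of the classes $e_f$, $f\in\T$. Then \emph{no hypersurface of $X$ has a finite $\Gamma$-orbit}. Indeed, its class would be fixed by a power of every $f\in\T$. By~\eqref{eq:eichler}, it would be orthogonal to every $e_f$, and hence to $a$.

Let $\mathcal R$ be the set of real structures on $X$ that preserve $a$, for the action on $\NS(X)$ induced by taking images of divisors. The composition of two of them is an automorphism that fixes $a$, so $\mathcal R$ is finite.

\begin{thm}\label{thm:real}
Every admissible set $S$ of dimension $2n$ is the real locus of some $s\in\mathcal R$. If $F\subset S$ is $\Gamma_S$-invariant and is the closure of a union of components of $S_{g,h}$, then $F$ is a union of components of $S$.
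\end{thm}
\begin{proof}
The projection $S_\C\to X$ is generically finite. Let $X'\to X$ be the normalization of $X$ in the function field of $S_\C$. Its branch locus is $\Gamma_S$-invariant, and by purity it is empty or a hypersurface. So it is empty. As $X$ is simply connected, $S_\C\to X$ is birational. The same holds for the second projection. Hence $S_\C$ is the graph of a birational map $s\colon X\dashrightarrow\overline X$ that commutes with $\Gamma_S$.

Both varieties have trivial canonical bundle, so $s$ is an isomorphism in codimension one. It induces an automorphism $s^*$ of the lattice $\NS(X)=\NS(\overline X)$ that preserves effective classes and commutes with $\Gamma_S$. By~\eqref{eq:eichler}, $s^*$ preserves each line $\R e_f$. It fixes $e_f$, because a positive multiple of $e_f$ is effective. So $s^*a=a$. Thus $s$ identifies the section rings of two ample line bundles, and it is an isomorphism. Since $S_\C$ is invariant under the exchange of the two factors, $s$ is an anti-holomorphic involution of $X$. We conclude that $s\in\mathcal R$ and $S=\Fix(s)$.

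In particular, $S$ is a manifold of dimension $2n$. If $F$ is not a union of components of $S$, then its boundary $\partial F$ in $S$ disconnects one of them. So $\partial F$ is an invariant semi-algebraic set of dimension $2n-1$. Then $(\partial F)_\C\subset S_\C\cong X$ has a component which is a hypersurface with finite $\Gamma$-orbit. This is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
By Lemma~\ref{lem:dimensions}, an admissible set is $X$ or has dimension $2n$. The first statement follows from Theorems~\ref{thm:orbits} and~\ref{thm:real}. For the second, note that automorphisms multiply $\sigma$ by scalars of modulus one. So $|\sigma^n|$ defines a finite $\Gamma$-invariant measure on the union of the translates of $S=\Fix(s)$. It has positive density because real loci are totally real. By Theorem~\ref{thm:measures}, an ergodic measure $\mu$ with Zariski dense support in this union is equivalent to the restriction of $|\sigma^n|$ to that support. The Radon--Nikodym derivative is invariant, hence constant.
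\end{proof}

\begin{cor}\label{cor:K3}
Assume that $X$ is a K3 surface, that $\Gamma$ is large, and that no curve has a finite $\Gamma$-orbit. Then the hypotheses of Theorem~\ref{C} hold and every infinite orbit is Zariski dense.
\end{cor}
\begin{proof}
Elliptic curves are simple. Let $a$ be the sum of finitely many classes $e_f$ that span the same space as all of them. This class is nef and big. The curves orthogonal to $a$ are finite in number, and they are exactly the curves orthogonal to every $e_f$. So $\Gamma$ permutes them, and there are none. Hence $a$ is ample. Finally, the Zariski closure of an infinite orbit cannot have dimension one.
\end{proof}

\subsection{Examples}\label{sec:examples}

\begin{ex}\label{ex:hilbert}
Let $\Sigma$ be a K3 surface with a real structure such that $\Sigma(\R)\neq\emptyset$, and let $\Gamma$ be a large group of real automorphisms. One can take a general real surface of degree $(2,2,2)$ in $(\mathbb P^1)^3$ with real points, and the group generated by its three involutions. The induced action on the Hilbert scheme $X=\Sigma^{[n]}$ is large. For $0\leq j\leq n$, consider the reduced subschemes $\{p_1,\ldots,p_n\}$ with $p_{j+1},\ldots,p_n\in\Sigma(\R)$. Their $\R$-Zariski closure is admissible of dimension $2n+2j$. By Lemma~\ref{lem:open}, it contains a Zariski dense orbit whose closure has that dimension.
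\end{ex}

\begin{ex}\label{ex:kummer}
Examples of the following kind are discussed in~\cite{CD-inv}. Let $E$ be an elliptic curve that is not isogenous to $\overline E$, and let $\mathrm{SL}_2\Z$ act on the Kummer surface of $E\times E$. The twists have isotrivial fibrations. If $C\subset E$ is a circle subgroup, then the image of $C\times C$ is the closure of a Zariski dense orbit, and it supports an ergodic measure. It is not semi-algebraic, for otherwise $C_\C\subset E\times\overline E$ would be an elliptic curve isogenous to both factors.
\end{ex}

\begin{ex}\label{ex:generic}
We adapt the construction of~\cite{AV17} to satisfy the hypotheses of Theorem~\ref{C} for any $n\geq2$. Let $X_0$ be the compactified relative Jacobian of the primitive linear system of genus $n$ curves on a K3 surface of Picard number one. Its Lagrangian fibration, of class $e$, has Zariski dense monodromy in $\mathrm{Sp}_{2n}$. The fibration extends to the small deformations of $X_0$ on which $e$ stays of type $(1,1)$~\cite{Mat}, and the monodromy group can only grow. These fibrations are therefore non-isotrivial, with simple very general fiber.

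Choose real $(1,1)$-classes $v_1,v_2$ that span, together with $e$, a space of signature $(1,2)$. Let $p$ be a large prime. Choose integral classes $v_1',v_2'$, with directions very close to those of $v_1,v_2$, such that $e,v_1',v_2'$ reduce modulo $p$ to a basis of a totally isotropic subspace. On the saturation $L$ of their span, $q$ only takes values divisible by $p$. There are small deformations $X$ of $X_0$ with $\NS(X)=L$, and they are projective.

The walls of the ample cone are defined by integral classes whose negative square is bounded in terms of the deformation type. For $p$ large, $X$ has no walls, and the Torelli theorem shows that the image of $\Aut(X)$ in $\mathrm O(L)$ has finite index; see~\cite{AV17}. This image contains a parabolic element fixing $e$, and the orbit of $e$ spans $L_\R$. So Theorem~\ref{C} applies to $\Gamma=\Aut(X)$.

A real structure induces an isometry of $H^2(X,\Z)$ that exchanges $H^{2,0}$ and $H^{0,2}$. This confines the period of $X$ to a countable union of proper real analytic subsets. A very general $X$ as above thus has no real structure. On it, every Zariski dense orbit is dense, and the volume is the only ergodic invariant probability measure with Zariski dense support.
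\end{ex}

\end{document}
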